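# Infinity-harmonic functions in all dimensions: unique continuation, the exponent 4/3, and estimates uniform in p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Schwarz lemma for ∞-harmonic functions in every dimension and deduce strong unique continuation. At a critical point, an ∞-harmonic function vanishes to order at least 4/3, with an absolute constant. This is the $C^{1,1/3}$ conjecture at critical points. We also prove that $p$-harmonic functions satisfy $C^{1,\alpha}$ estimates uniformly as $p\to\infty$, with $\alpha$ independent of the dimension, and that their optimal Hölder exponent tends to 1/3.

## 1. Introduction

Let $n\ge2$ and write $A[\xi]=\xi^TA\xi$. A continuous function is *∞-harmonic* if it solves $D^2u[Du]=0$ in the viscosity sense. Aronsson's example $|x_1|^{4/3}-|x_2|^{4/3}$ [A] suggests that the optimal regularity is $C^{1,1/3}$.

### Previous results

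In the plane, Savin [S] proved $C^1$ regularity, Evans and Savin [ESa] proved $C^{1,\alpha}$, and Xu [X] proved $C^{1,1/3}$; see also [STU]. For $n\ge3$, Evans and Smart [ESm] proved everywhere differentiability. The preprint [OAI] proves a $C^{1,\alpha}$ estimate with a non-explicit exponent depending on $n$.

Peng, Zhang and Zhou [PZZ] proved that $p$-harmonic potentials of convex rings converge in $C^1$ as $p\to\infty$. They note that for general solutions this is open even in the plane. Xu [X] also asks for estimates uniform in $p$.

Let $\alpha_n(p)$ be the supremum of the exponents for which $p$-harmonic functions have interior $C^{1,\alpha}$ estimates. The planar examples of Iwaniec and Manfredi [IM] give
$$\alpha_n(p)\le\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}\longrightarrow\frac13 .$$
Oh [Oh] proved equality for $p>2$ near 2. For large $p$, Ma, Wang and Zhu [MWZ] proved a Liouville theorem for growth of order $1+B/(p-1)$, with $B$ fixed, and deduced the $C^{p'}$ conjecture in that range. Their exponents $B/(p-1)$ tend to zero.

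### New results

**Theorem A (Schwarz lemma, unique continuation).** Let $u$ be ∞-harmonic in $B_1\subset\mathbb R^n$ with $|u|\le1$, and let $k>1$. If $u(x)=O(|x|^k)$ at $0$, then
$$|u(x)|\le \mathrm e\,|x|^k\quad\text{in }B_1,\qquad \mathrm e=2.718\ldots$$
Consequently, if $u$ is ∞-harmonic and nonconstant in a domain, then $u-u(x_0)$ vanishes to finite order at every $x_0$, and $\{Du=0\}$ has measure zero.

**Theorem B (the exponent 4/3).**

1. If $u$ is ∞-harmonic in $B_1$, $|u|\le1$, $u(0)=0$ and $Du(0)=0$, then $|u(x)|\le\mathrm e|x|^{4/3}$ in $B_1$ and $|Du(x)|\le7|x|^{1/3}$ in $B_{1/2}$.
2. If $u$ is ∞-harmonic in $\mathbb R^n$ and $|u|\le C(1+|x|)^k$ for some $k<4/3$, then $u$ is affine.

Aronsson's example shows that 4/3 is sharp in both statements.

**Theorem C (uniformity in $p$).** There is an absolute constant $\alpha>0$, and there are $p_0(n)$ and $C(n)$, such that every bounded $p$-harmonic function in $B_1$ with $p_0\le p\le\infty$ satisfies
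$$\|Du\|_{C^{0,\alpha}(B_{1/2})}\le C(n)\|u\|_{L^\infty(B_1)}.$$
In particular, whenever $p$-harmonic functions converge locally uniformly as $p\to\infty$, so do their gradients.

**Theorem D.** In every dimension, $\lim_{p\to\infty}\alpha_n(p)=1/3$.

To my knowledge, Theorems A, B and D are new for $n\ge3$, and Theorem C is new for all $n\ge2$. I do not prove $C^{1,1/3}$ regularity at noncritical points for $p=\infty$, $n\ge3$. The estimates behind Theorem D have constants depending on $p$. Theorem A concerns agreement with a constant; two different ∞-harmonic functions can agree on an open set.

### Tools

The proofs use the following published facts and none of the preprints above.

* **(a)** For $2<p<\infty$, $p$-harmonic functions are $C^1$ and obey the comparison principle. Where $Du\ne0$ they are smooth and solve $D^2u[Du]+(p-2)^{-1}|Du|^2\Delta u=0$. The function $|x|^{1-\nu}$, with $\nu=\frac{n-1}{p-1}$, is $p$-harmonic off $0$ [L].
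* **(b)** Sub- and supersolutions of the ∞-Laplace equation obey comparison on bounded open sets. Locally, the ∞-harmonic functions are exactly the uniform limits of $p$-harmonic functions as $p\to\infty$ [BDM, J].
* **(c)** An ∞-harmonic function is differentiable [ESm], and $r\mapsto\max_{\bar B_r(x)}(\pm u)$ is convex [C]. Hence $|Du(x)|\le r^{-1}\sup_{B_r(x)}|u|$.
* **(d)** The theorem on sums and the stability of half-relaxed limits [CIL, Theorem 3.2 and §6].
* **(e)** Classical solutions with bounded gradient of a smooth, uniformly elliptic equation $a_{ij}(Dv)v_{ij}=0$ have interior $C^2$ estimates [GT, Chapters 6 and 13].
* **(f)** A closed set is invariant under a smooth vector field if, whenever a ball touches the set from outside, the field is tangent to the ball at the contact point [B].

Sections 2 and 3 prove $C^1$ compactness as $p\to\infty$. Section 4 proves Theorem A, and Section 5 proves the other theorems.

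## 2. Dimension-free rigidity for the limit equation

In this section $z=(x,t)\in\mathbb R^m\times\mathbb R$, and **all constants are independent of $m$**. We consider continuous viscosity solutions of the Evans–Savin equation
$$D^2v[(D_xv,1)]=0.\tag{2.1}$$

The scheme of this section is that of the Liouville theorem in [OAI]: a variance-penalized envelope (compare [ALL]), propagation of its contact set, and rigidity for constant slopes. Here flatness is assumed only at large scales, the conclusion is uniform in $m$, and the propagation follows from a convexity lemma.

Equation (2.1) is invariant under translations, addition of $a+ct$, dilations $v(\rho z)/\rho$, the reversal $-v(x,-t)$, and the boosts $v(x+bt,t)-b\cdot x-|b|^2t/2$.

A *frame* at $(z_0,\rho)$ is an affine function $\ell=a+b\cdot x+(E-|b|^2/2)t$ such that
$$|v-\ell|\le\rho+\frac{|x-x_0-b(t-t_0)|^2}{\rho}\qquad\text{for all }x\text{ and }|t-t_0|<\rho .$$
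The symmetries take frames to frames and preserve $|b-b'|$ and $E-E'$. They can turn any given frame into $0$; we call this *normalizing*. We write $b(z,\rho)$ and $E(z,\rho)$ for the coefficients of a chosen frame.

**Proposition 2.1.** Let $R_j\to\infty$ and let $m_j$ be arbitrary. Let $v_j$ solve (2.1) in $\mathbb R^{m_j}\times(-2R_j,2R_j)$. Suppose $v_j$ has a frame at $(z_0,\rho)$ whenever $|t_0|<R_j$ and $1\le\rho\le R_j$, and that $0$ is a frame at $(0,2)$. Then $v_j$ is *asymptotically affine*: for each $A$ there are affine $\ell_j$ with $\sup_{|z|\le A}|v_j-\ell_j|\to0$.

Below, $j$ is always large enough that the frames used exist.

### Frames and slopes

Frames at $(z,\rho)$ and $(z',\rho')$ satisfy
$$|b-b'|+|E-E'|\le C\quad\text{if }\ \tfrac\rho2\le\rho'\le2\rho,\ \ |t'-t|\le\tfrac\rho4,\ \ |x'-x-b(t'-t)|\le\rho.\tag{2.2}$$
Indeed, normalize so that $z=0$, $\rho=1$, $\ell=0$. Then $\ell'$ is bounded on $B_1(x')\times\{t'\}$, which bounds $b'$. It is then bounded at $(x',t'+\frac14)$, which bounds $E'$.

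Suppose a frame of scale 1 or 2 centred within distance 1 of the origin is $0$. Chaining (2.2) shows that frames have bounded coefficients when $z$ and $\log\rho$ are bounded, and that
$$|E(z,1)|\le C(1+|x|)\ \ (|t|\le4),\qquad |b(z,\rho)|\le C_A+C\log\rho\ \ (|z|\le A,\ \rho\ge1).\tag{2.3}$$

Define the boost-invariant slopes
$$S^\pm_\tau(x,t)=\frac1\tau\sup_y\Big\{\pm\big(v(y,t\pm\tau)-v(x,t)\big)-\frac{|y-x|^2}{2\tau}\Big\}.$$
Normalizing the frame at $(z,4\tau)$ shows that
$$|S^\pm_\tau(z)-E(z,\tau)|\le C,\qquad\text{and maximizers satisfy }\ |y-x|\le(|b(z,\tau)|+C)\tau.\tag{2.4}$$

**Lemma 2.2.** Let $v_1,\dots,v_N$ solve (2.1), and let $\theta_i\ne0$. Let $\Phi(x_1,\dots,x_N,t)$ and $\psi(t)$ be smooth, with
$$\Phi_t+\sum_i\frac{|D_{x_i}\Phi|^2}{2\theta_i}=0,\qquad\psi''<0 .$$
Then $\sum\theta_iv_i(x_i,t)-\Phi-\psi$ has no local maximum.

*Proof.* Put $\phi=\Phi+\psi$, $P_i=D_{x_i}\phi/\theta_i$ and $X=(P_1,\dots,P_N,1)$. Differentiating the equation for $\Phi$ along $X$ gives $D^2\phi[X]=\psi''<0$. Adding a quartic to $\phi$ makes a given maximum strict and preserves this inequality nearby.

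For large $K$, the function
$$\sum\theta_iv_i(x_i,t_i)-\phi(x_1,\dots,x_N,t_1)-K\sum(t_i-t_1)^2$$
has a nearby local maximum. Let $H$ be the Hessian of the subtracted terms there. For each $\varepsilon>0$, the theorem on sums gives matrices $M_i$ from the closed superjets of $\theta_iv_i$ with $\operatorname{diag}(M_i)\le H+\varepsilon H^2$. For either sign of $\theta_i$, (2.1) gives $M_i[(P_i,1)]\ge0$.

Evaluate on the vector $((P_i,1))_i$ and let $\varepsilon\to0$. The $K$-term contributes nothing, so $D^2\phi[X]\ge0$, a contradiction. ∎

Thus a supremum of expressions $\sum\theta_iv_i-\Phi$ is convex in $t$ whenever it is attained and continuous in $t$. In particular
$$w(\zeta,t)=\sup_x\Big\{v(x,t)-\frac{|x-\zeta|^2}{2(t-T)}\Big\}\tag{2.5}$$
is convex for $t>T$. Since $w(\zeta,T+)=v(\zeta,T)$, the slopes $S^\pm_\tau$ are nondecreasing in $\tau>0$.

**Lemma 2.3.** Proposition 2.1 holds if, in addition, $S^\pm_\tau(0)-S^\pm_1(0)\to0$ for each fixed $\tau\ge1$.

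*Proof.* Subtract $a+ct$ with bounded coefficients, and reverse if necessary, so that $v_j(0)=0$ and $S^+_1(0)=0\le S_1^-(0)$.

Let $|(y,s)|\le A$ and let $\tau$ be large. By (2.3) and (2.4), a maximizer $x$ for $S^+_{\tau-s}(y,s)$ has $|x|\le C_A\tau\log\tau$. Since $v_j(x,\tau)\le|x|^2/2\tau+o(1)$, we get
$$S^+_{\tau-s}(y,s)\le C_A\tau^{-1}\log^2\tau+o(1).$$
As $\tau$ is arbitrary, monotonicity gives, uniformly on bounded sets,
$$v_j(x,t)-v_j(y,s)\le\frac{|x-y|^2}{2(t-s)}+o(1)\qquad(t>s).\tag{2.6}$$

Fix a large $\tau$ again and take maximizers $x_\pm$ for $S_\tau^\pm(0)\ge0$. Then $\pm v_j(x_\pm,\pm\tau)\ge|x_\pm|^2/2\tau$. Applying (2.6) to these two points gives $|x_++x_-|\to0$. Put $b=x_+/\tau$, so that $|b|\le C\log\tau$. Applying (2.6) between $(x,t)$ and each of the two points gives
$$\Big|v_j(x,t)-b\cdot x+\frac{|b|^2t}2\Big|\le\frac{|x-bt|^2}{2(\tau-|t|)}+o(1).$$
On $|z|\le A$ this is at most $C_A\tau^{-1}\log^2\tau+o(1)$. ∎

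### The envelope

For $t>0$ let
$$V(x,t)=\sup\Big\{\sum\theta_i\Big(v(x_i,t)-\frac{|x_i-x|^2}{2t}\Big):\ \theta_i>0,\ \sum\theta_i=1,\ \sum\theta_ix_i=x\Big\}.$$
Then $V-|x|^2/2t$ is the concave envelope in $x$ of $v-|x|^2/2t$. The latter function tends to $-\infty$ quadratically, by a frame of scale greater than $2t$. Hence the supremum is attained. Convex duality gives, with $T=0$ in (2.5),
$$V(x,t)=\min_\zeta\big\{w(\zeta,t)+|x-\zeta|^2/2t\big\}.\tag{2.7}$$
In particular $V$ is continuous. For affine $\ell$, the definition gives
$$|v(y,t)-\ell(y)|\le\mu+\frac{|y-x|^2}{2t}\ \text{ for all }y\quad\Longrightarrow\quad0\le(V-v)(x,t)\le2\mu.\tag{2.8}$$
So $V-v\to0$ locally uniformly as $t\downarrow0$. Put
$$\delta(t)=\sup_x(V-v)(x,t).$$
By (2.8), $\delta(t)\le2\rho$ if frames of scale $\rho\ge2t$ exist. Boosts, spatial translations and addition of $a+ct$ leave $\delta$ unchanged.

We now localize this supremum. Suppose frames exist for $|t_0|\le20$ and $1\le\rho\le20$, and normalize the frame at $((0,1),1)$. For $0<h<\frac12$ and $0<t\le3$ set
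$$Q=\frac{|d+s|^2}{4(4+t)}+\frac{|d-s|^2}{4(4-t)},\qquad d=\sqrt{\frac{14}h}\,(x-y),\quad s=\sqrt{\frac h{14}}\,\frac{x+y}2,$$
$$\mu_h(t)=\sup_{x,y}\{V(x,t)-v(y,t-h)-Q(x,y,t)\}.$$
Direct computation gives
$$Q_t+\tfrac12|D_xQ|^2-\tfrac12|D_yQ|^2=0,\qquad Q\ge\frac{|x-y|^2}{2h}+ch(|x|^2+|y|^2).$$
Therefore
$$V(x,t)-v(y,t-h)-Q\le(V-v)(x,t)+hS_h^-(x,t)-ch(|x|^2+|y|^2),\tag{2.9}$$
where $S^-_h\le S^-_1\le C(1+|x|)$ by (2.3) and (2.4).

So the supremum defining $\mu_h$ may be taken over a compact set. Apply Lemma 2.2 with weights $(\theta_i,-1)$ and
$$\Phi=\sum\theta_i\frac{|x_i-\bar x|^2}{2t}+Q(\bar x,y,t),\qquad\bar x=\sum\theta_ix_i.$$
It shows that **$\mu_h$ is convex**. By (2.9),
$$\mu_h\le\delta+Ch,\qquad\limsup_{t\downarrow0}\mu_h(t)\le Ch .$$
Taking $y=x$ gives $\liminf_{h\to0}\mu_h\ge\delta$. It follows that $\delta(t)/t$ is nondecreasing on $(0,3]$. By dilation, $\delta_j(t)/t$ is nondecreasing on $(0,R_j/10]$.

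**Lemma 2.4.** Under the hypotheses of Proposition 2.1, $\delta_j(\tau)\to0$ for every $\tau>0$.

*Proof.* Otherwise, along a subsequence, the monotone function $\delta_j(t)/t$ lies in a fixed interval $[\eta,4]$, $\eta>0$, for $\max(\tau,1)\le t\le R_j/10$. By the pigeonhole principle it is almost constant over arbitrarily long ranges of dyadic scales. Dilating from the middle of such ranges, we may assume
$$\delta_j(t)\to Mt\quad\text{uniformly on bounded intervals},\qquad M>0,$$
and that frames eventually exist for all bounded $t_0$ and $\log\rho$. Call $z_j=(x_j,t)$ a *contact sequence at time $t$* if $(V_j-v_j)(z_j)\to Mt$. One exists at time 1.

**Claim.** If $z_j$ is a contact sequence at time $t$ and $0<t'\le2t$, there is a contact sequence $z_j'$ at time $t'$ such that, for large $j$,
$$|x_j'-x_j-b(z_j,t)(t'-t)|\le Ct,\qquad E(z'_j,t')\ge E(z_j,t)-C.$$
The constant $C$ does not depend on $t'$.

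To prove this, arrange that $t=1$, $z_j=(0,1)$, and the frame at $(z_j,1)$ is $0$. Choose $h=h_j\to0$ so slowly that $\delta_j(t)\le Mt+h$ on $(0,3]$ and $(V_j-v_j)(0,1)\ge M-h$.

For $1\le t\le2$ we have $w(\zeta,t)+|\zeta|^2/2t\ge|\zeta|/2-C$. So the minimizers in (2.7) at $x=0$ are bounded. For bounded $\zeta$, the function $w(\zeta,\cdot)$ is bounded and convex on $[\frac12,3]$. Hence $V_j(0,\cdot)$ is $C$-Lipschitz on $[1,2]$, and
$$\mu_h(1+h)\ge V_j(0,1+h)-v_j(0,1)\ge M-Ch .$$
The convex function $\mu_h(t)-Mt$ is therefore at most $Ch$ on $(0,3]$ and at least $-Ch$ at $1+h$. With a larger $C$, it is at least $-Ch$ on $(0,2]$.

Take a maximizing pair $(x,y)$ at time $t'$. Then (2.9) gives
$$|x|\le C,\qquad(V_j-v_j)(x,t')\ge Mt'-Ch,\qquad S_h^-(x,t')\ge-C.$$
Since $S^-_{t'}\ge S^-_h$ for large $j$, (2.4) proves the claim.

Fix $N$ and put $t_i=2^{i-N}$. Apply the claim with $t=1$, $t'=t_0$ to obtain a contact sequence $z^0$; we suppress $j$. By (2.2) and (2.4),
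$$S_1^\pm(z^0)-S^\pm_{t_0}(z^0)\le C.\tag{2.10}$$
Starting from $z^0$, apply the claim repeatedly with $t'=2t$. This gives contact sequences $z^i$ at the times $t_i$, $i\le N$. Consecutive vectors $b(z^i,t_i)$ differ by at most $C$, so
$$|x^i-x^0-b(z^i,t_i)(t_i-t_0)|\le C\sum_{l<i}(1+i-l)t_l\le Ct_i.\tag{2.11}$$

For each $N$, choose $j$ so large that all these statements hold and $(V_j-v_j)(z^i)\ge Mt_i/2$ for all $i\le N$. By (2.10), for some $i$ both slopes $S^\pm_\tau(z^0)$ vary by at most $C/\sqrt N$ on $t_i\le\tau\le2^{\lfloor\sqrt N\rfloor}t_i$.

Centre at $z^0$, dilate by $t_i$, and normalize. By Lemma 2.3 the resulting functions are asymptotically affine as $N\to\infty$. By (2.11) the image of $z^i$ stays bounded, and the penalty in the envelope there is now $|y-x|^2/2$. A frame of scale 4 bounds the functions at that time by $C+C|y|+|y|^2/4$. So (2.8) applies with $\mu=o(1)$. This contradicts $V-v\ge M/2$ at that point. ∎

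*Proof of Proposition 2.1.* Apply Lemma 2.4 to bounded time translates of $v_j$ and of its reversal, with $\tau$ arbitrarily large. Then
$$\sum\theta_iv_j(x_i,t)-v_j\Big(\sum\theta_ix_i,t\Big)\to0,$$
uniformly over convex combinations of bounded points and over bounded times. So the concave and convex envelopes of $v_j(\cdot,t)$ on any fixed ball differ by $o(1)$. Separating them by an affine function gives
$$v_j=a_j(t)\cdot x+c_j(t)+o(1)\quad\text{uniformly on bounded sets}.$$
The $c_j$ are locally bounded. The frame at $(0,2L)$ and (2.3) give $|a_j|\le C\log L+o(1)$ on $[-L,L]$, for $L\ge2$.

Take $T=-L-1$ in (2.5). The maximizers stay bounded by (2.4). Hence, for bounded $\zeta$ and $|t|\le L$,
$$w_j(\zeta,t)=a_j(t)\cdot\zeta+c_j(t)+\tfrac12(t-T)|a_j(t)|^2+o(1).$$
The left side is convex in $t$. Divide by $|\zeta|$, which can be arbitrarily large, and use all directions of $\zeta$. This shows that $a_j$ differs by $o(1)$ from its linear interpolant on $[-L,L]$.

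Since $L^{-1}\log L\to0$, we get $a_j(t)=a_j(0)+o(1)$ for bounded $t$. Then $c_j$ is convex up to $o(1)$, and by reversal it is concave up to $o(1)$. ∎

## 3. Flat $p$-harmonic functions

Here points of $\mathbb R^n$ are denoted by $y$. Constants $C$ are absolute, and constants $C_n$ may depend on $n$.

### A Lipschitz lemma

The next lemma uses the method of Ishii and Lions [IL]. Doubling of variables after an anisotropic rescaling is also used in [MWZ].

**Lemma 3.1.** For each $A\ge1$ there is $L=L(n,A)$ with the following property. Let $v\in C^1(\bar B_1)$ with $[v]_{C^{0,0.99}}\le A$. Suppose that near each point where $L/2\le|Dv|\le2L$, the function $v$ is $C^2$ and solves $\operatorname{tr}(\sigma\sigma^T(Dv)D^2v)=0$. Suppose that on this range of gradients
$$|\sigma|+|D\sigma|\le AL^2,\qquad|\sigma(\xi)^{-1}\xi|\le AL|\xi|.$$
Then $|Dv|\le L$ in $B_{1/2}$.

*Proof.* Constants in this proof depend on $n$ and $A$. Fix $z_0\in B_{1/2}$ and let $\omega(d)=d-d^{3/2}/10$. It suffices to show that
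$$v(z)-v(z')-L\omega(|z-z'|)-|z-z_0|^2\le0 .$$
At a positive maximum write $z-z'=d\,e$ with $|e|=1$. Then $L\le2Ad^{-0.01}$ and $|z-z_0|^2\le Ad^{0.99}$. For large $L$, therefore, $d$ is small and both points are interior. Moreover
$$Dv(z')=L\omega'(d)e,\qquad Dv(z)=Dv(z')+2(z-z_0).$$
The corresponding matrices $\sigma'$ and $\sigma$ satisfy $|\sigma-\sigma'|^2\le CL^4d^{0.99}$.

Choose an orthonormal basis $f_i$ with $\sigma'f_1$ parallel to $e$. Then $|\sigma'f_1|\ge1/(AL)$. Sum the second-derivative inequalities in the directions $(\sigma f_1,-\sigma'f_1)$ and $(\sigma f_i,\sigma'f_i)$, $i>1$. The terms containing $v$ vanish by the equation, leaving
$$0\le-cL^{-1}d^{-1/2}+CL^5d^{-0.01}+CL^4\le-cd^{-0.49}+Cd^{-0.06}.$$
This is false for large $L$. ∎

For large $p$, comparison with $|y-y_0|^{1-\nu}$ gives a uniform interior $C^{0,0.99}$ estimate. Apply Lemma 3.1 with
$$\sigma=\hat\xi\otimes\hat\xi+(p-1)^{-1/2}(I-\hat\xi\otimes\hat\xi),\qquad\hat\xi=\xi/|\xi|.$$
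Together with (c), this gives the known bound
$$|Du(y)|\le C_nr^{-1}\operatorname{osc}_{B_r(y)}u\qquad\text{for all large }p\le\infty.\tag{3.1}$$

### Improvement of flatness

A *$\lambda$-fit* for $u$ at $(y_0,r)$ is a nonconstant affine function $\ell$ with
$$|u-\ell|\le|D\ell|\Big(\lambda r+\frac{|(y-y_0)^\perp|^2}r\Big)\quad\text{in }B_r(y_0),$$
where $\perp$ is the projection orthogonal to $D\ell$.

Let $\lambda$ be small, and let $\ell,\ell'$ be $\lambda$-fits at $(y,r)$ and $(y',r')$. Suppose $r/2\le r'\le2r$, $|y'-y|\le r/4$ and $|(y'-y)^\perp|\le\sqrt\lambda\,r$, with $\perp$ referring to $\ell$. Then
$$|D\ell'-D\ell|\le C\sqrt\lambda\,|D\ell|,\qquad\big||D\ell'|-|D\ell|\big|\le C\lambda|D\ell|.\tag{3.2}$$
To see this, take $r=|D\ell|=1$. On $B_{\sqrt\lambda}(y')$ we have $|\ell-\ell'|\le C\lambda(1+|D\ell'|)$, which gives the first inequality. Then $|\ell-\ell'|\le C\lambda$ at $y'$ and at $y'+D\ell/4$, which gives the second.

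Following [ESa], write $u(\sqrt\lambda\,x,t)=t+\lambda v(x,t)$, and put $\varepsilon=1/((p-2)\lambda)$. The $p$-Laplace equation becomes
$$D^2v[(D_xv,1+\lambda v_t)]+\varepsilon\big(\lambda|D_xv|^2+(1+\lambda v_t)^2\big)(\Delta_xv+\lambda v_{tt})=0.\tag{3.3}$$

**Lemma 3.2.** Fix $n$. If such functions $v_j$ are locally bounded and $\lambda_j,\varepsilon_j\to0$, then a subsequence converges locally uniformly to a solution of (2.1).

*Proof.* Pass to a subsequence along which the suprema and infima on all rational balls converge. The half-relaxed limits $\overline v$ and $\underline v$ are a subsolution and a supersolution of (2.1). We must show that they agree.

Suppose instead, after translating, that $\overline v(0)=0$ and $\underline v(0)=-J<0$. Choose $z_j\to0$ with $v_j(z_j)\to-J$. In coordinates centred at $z_j$, the function
$$\phi_j=\lambda_j^{-1}\big((1+A\lambda_j)(\lambda_j|x|^2+t^2)^{(1-\nu_j)/2}-t\big)$$
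solves (3.3) off $z_j$ and vanishes at $z_j$. Since $\nu_j=o(\lambda_j)$, we have
$$\phi_j\ge\max(\sqrt{2A}\,|x|,A|t|)-o(1),\qquad\phi_j\to At+\frac{|x|^2}{2t}\quad\text{locally uniformly for }t>0 .$$
For large $A$, comparison in a fixed punctured ball gives
$$\overline v\le-J+At+|x|^2/2t\qquad\text{near }0,\ t>0.$$

On the cylinder $|x|^2\le J\rho$, $|t|\le\rho$, let
$$\psi=\frac1{20}\Big(\frac{4|x|^2}\rho-J\Big(1+\frac t\rho\Big)^2+\frac J2\Big).$$
Then $D^2\psi[(D_x\psi,1)]\le(-0.1+0.064)J/\rho^2<0$. Let $\rho$ be small. On the side and bottom, $\overline v\le J/40\le\psi$ by upper semicontinuity. On the top, $\overline v\le-J/2+A\rho\le\psi$. Hence $\overline v(0)\le\psi(0)<0$, a contradiction. ∎

**Lemma 3.3.** There are an absolute constant $R\ge2$ and constants $\lambda_n,K_n>0$ with the following property. Let $p<\infty$ and $K_n/(p-2)\le\lambda\le\lambda_n$. Let $u$ be $p$-harmonic in $B_{2R}$, with $\lambda$-fits at all $(y,r)\in B_R\times[1,R]$. Then $u$ has a $\lambda/2$-fit at $(0,r)$ for $\frac12\le r\le1$.

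*Proof.* Rotate and normalize so that the fit at $(0,2)$ is $y_n$. Then $|v|\le2+|x|^2/2$ on the image of $B_2$.

Suppose that $|v-\ell|\le\frac1{10}$ on the cylinder $\{|x|\le A,\ |t|\le1\}$ for some affine $\ell$. The coefficients of $\ell$ are then bounded by an absolute constant. As a function of $y$, $t+\lambda\ell$ has gradient of length $1+O(\lambda)$, and its projection satisfies $|y^\perp|\ge\sqrt\lambda(|x|-C)$ in $B_1$. For a large absolute $A$ and small $\lambda$,
$$|v-\ell|\le C+C|x|+|x|^2/2\le(1-C\lambda)(|x|-C)^2\qquad(|x|\ge A).$$
So $t+\lambda\ell$ is the required fit.

By Proposition 2.1, there is an absolute $R$ such that every solution satisfying its hypotheses with $R_j=R$, in any dimension, is within $\frac1{20}$ of an affine function on this cylinder.

If the lemma failed for this $R$ and some $n$, there would be counterexamples with $\lambda_j,\varepsilon_j\to0$. Chain (3.2), first along the axes of successive fits and then horizontally. This shows that the fits, written in the variables $(x,t,v)$, have locally bounded coefficients. So the $v_j$ are locally bounded in $\{|t|<2R\}$. By Lemma 3.2 a subsequence converges to a solution of (2.1), and limits of fits are frames. The cylinder estimate then holds for large $j$, a contradiction. ∎

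**Proposition 3.4.** There are an absolute constant $\alpha_0\in(0,1)$ and constants $\eta_n>0$ and $p_n$ with the following property. If $p_n\le p<\infty$, $u$ is $p$-harmonic in $B_1$, and $|u-y_n|\le\eta_n$, then
$$|Du-e_n|\le\tfrac12\ \text{ in }B_{1/4},\qquad[Du]_{C^{0,\alpha_0}(B_{1/4})}\le C_n.$$

*Proof.* Define $\beta$ by $(2R)^\beta=2$. Fix a small $\lambda_0\le\lambda_n$, and put
$$\lambda_*=\frac{K_n}{p-2}=\lambda_0r_*^\beta,\qquad\lambda(r)=\max(\lambda_0r^\beta,\lambda_*),\qquad r_0=\frac1{16R}.$$
For large $p$ we have $r_*<r_0$.

Consider the statement that $u$ has $\lambda(\rho)$-fits at all $(y,\rho)\in B_{1/2+2Rr}\times[r,\frac1{16}]$. It holds for $r=r_0$, with the fit $y_n$, if $\eta_n$ is small. It passes from $r$ to $r/2$ by Lemma 3.3 with $\lambda=\lambda(Rr)$, because $\lambda(Rr)/2\le\lambda(r/2)$. So these fits exist at all centres in $B_{1/2}$ and all scales $r\le r_0$.

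Let $\xi(y,r)$ be their gradients. Summing (3.2) gives, for $r_*\le r\le r_0$,
$$|\xi(y,r)-e_n|\le C\sqrt{\lambda_0}\le\tfrac14,\qquad|\xi(y,r)-\xi(y,r_*)|\le C\sqrt{\lambda(r)}.\tag{3.4}$$

To treat scales below $r_*$, fix $y_0\in B_{1/4}$. Translate, dilate and normalize so that $(y_0,r_*)$ becomes $(0,1)$, with fit $y_n$. Define $v$ using $\lambda=\lambda_*$, so that $\varepsilon=1/K_n$.

By (3.2), a fit of scale $2^{-i}$ centred at a point with $|(x,t)|\le1$ has direction within $C(i+1)\sqrt\lambda$ of $e_n$, and $|\log|D\ell||\le C(i+1)\lambda$. Hence
$$|v(z)-v(z')|\le C(i+1)^2\mathrm e^{Ci\lambda}2^{-i}\qquad\text{if }|z-z'|<2^{-i}.$$
So $[v]_{C^{0,0.99}(B_1)}\le C$.

If $|Dv|\le2L$ and $\lambda L^2$ is small, the coefficient matrix $a$ of (3.3) satisfies $c_nL^{-2}I\le a\le C_nL^2I$ and $|Da|\le C_nL$. So for large $p$, Lemma 3.1 applies with $\sigma=\sqrt a$ and gives $|Dv|\le C_n$ in $B_{1/2}$. There $Du\ne0$ and (3.3) is uniformly elliptic, so (e) gives $|D^2v(0)|\le C_n$. In the original variables,
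$$|Du(y_0)-\xi(y_0,r_*)|\le C_n\sqrt{\lambda_*},\qquad|D^2u(y_0)|\le C_n/r_*.\tag{3.5}$$
With (3.4), this proves the first assertion.

Set $\alpha_0=\beta/(2+\beta)$. Given $y,y'\in B_{1/4}$, write $|y-y'|=r\sqrt{\lambda(r)}$. We may assume $r\le r_0$. If $r\ge r_*$, then (3.2), (3.4) and (3.5) give
$$|Du(y)-Du(y')|\le C_n\sqrt{\lambda(r)}\le C_n|y-y'|^{\alpha_0}.$$
If $r<r_*$, the Hessian bound in (3.5) gives the same Hölder estimate. ∎

**Corollary 3.5.** Let $p_j\to\infty$, where $p_j=\infty$ is allowed. Every locally bounded sequence of $p_j$-harmonic functions has a subsequence converging in $C^1_{\rm loc}$. After decreasing $\eta_n$, Proposition 3.4 also holds for $p=\infty$.

*Proof.* First let $p_j<\infty$. By (3.1), a subsequence converges locally uniformly to an ∞-harmonic function $u$, which is differentiable at each $y$. If $Du(y)=0$, then (3.1) makes $|Du_j|$ arbitrarily small near $y$ for large $j$. If $Du(y)\ne0$, Proposition 3.4 applies at a fixed small scale about $y$. So $(Du_j)$ is equicontinuous at every point, and the Arzelà–Ascoli theorem applies.

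By (b), every ∞-harmonic function is therefore locally a $C^1$ limit of $p$-harmonic functions. This extends Proposition 3.4, and then the argument above, to $p=\infty$. ∎

## 4. The Schwarz lemma

Fix $k>1$ and put $k'=k/(k-1)$. For $|f|\le1$, define $g(f)\ge k$ by
$$f^2=\frac{g^2}k-(k-1)\Big(\frac gk\Big)^{2k'}.\tag{4.1}$$
The right side equals 1 at $g=k$ and has negative derivative for $g>k$. So $g$ is continuous, smooth on $(-1,1)$, and decreasing in $|f|$. Put
$$G(x,u)=|x|^{k-1}g(u/|x|^k).$$

Let $F$ be the solution of $F'=-\sqrt{g(F)^2-k^2F^2}$ that decreases strictly from $1$ to $-1$ on $[0,2\theta]$. Then $F(\theta)=0$, and the substitution $g^2=k^2s^{k-1}$ gives
$$\theta=\theta(k)=\frac12\int_1^{k'}\sqrt{\frac{s-1}{k'-s}}\,\frac{ds}s=\frac\pi2\Big(1-\sqrt{1-1/k}\Big).\tag{4.2}$$
For a unit vector $\sigma$, define
$$U_\sigma(x)=|x|^kF(\angle(x,\sigma))\quad\text{on }K_\sigma=\{\angle(x,\sigma)\le2\theta\}.$$
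This is Aronsson's planar solution [A], rotated about $\sigma$. It is $C^1$, and $|DU_\sigma|=G(x,U_\sigma)$.

For $0<\angle(x,\sigma)<2\theta$ it is smooth and ∞-harmonic. Indeed, differentiating the last identity along $DU_\sigma$, using (4.1) and $x\cdot DU_\sigma=kU_\sigma$, shows that $|DU_\sigma|$ is constant on streamlines. On the axis, $DU_\sigma$ is parallel to $\sigma$ and $U_\sigma$ is convex along the axis. Thus $U_\sigma$ is a subsolution in the whole interior of $K_\sigma$.

We show that $|u|\le|x|^k$ forces the gradient bound that $U_\sigma$ attains, in the spirit of Kröger's gradient comparison for eigenfunctions [K]. Write $w=|Du|^2$.

**Lemma 4.1.** Let $u$ be ∞-harmonic and let $\Psi(x,u,w)$ be smooth. Suppose $\Psi(x,u,|Du|^2)$ has a local maximum at $x_0$, where $w>0$ and $\Psi_w>0$. Then at $x_0$, with $N=\Psi_x+\Psi_uDu$,
$$N\cdot Du=0,\qquad D^2_{(x,u)}\Psi[(Du,w)]\le\frac{|N|^2}{2\Psi_w}.$$

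*Proof.* Take $p$-harmonic $u_p\to u$ in $C^1$ near $x_0$. Then $\Psi(x,u_p,|Du_p|^2)-|x-x_0|^4$ has local maxima at points $x_p\to x_0$, near which $u_p$ is smooth. Put
$$\xi=Du_p,\quad w=|\xi|^2,\quad\eta=D^2u_p\,\xi,\quad\varepsilon=\frac1{p-2},\quad a=\xi\otimes\xi+\varepsilon wI.$$
Differentiating $\operatorname{tr}(aD^2u_p)=0$ gives
$$\operatorname{tr}(aD^2w)=-2|\eta|^2+2\varepsilon w|D^2u_p|^2+4(\xi\cdot\eta)^2/w.$$
At $x_p$, the first-order condition is $N+2\Psi_w\eta=o(1)$, so $\eta$ is bounded. The second-order condition gives
$$\Psi_w\operatorname{tr}(aD^2w)+D^2\Psi[(\xi,w,2\xi\cdot\eta)]\le o(1).$$
Hence $\varepsilon|D^2u_p|^2$ is bounded, and $\xi\cdot\eta=-\varepsilon w\Delta u_p\to0$. Drop the nonnegative terms and let $p\to\infty$. ∎

Let $\mathcal C$ be the set of entire ∞-harmonic functions with $|u|\le|x|^k$. It is compact in $C^1_{\rm loc}$ and invariant under $u\mapsto\rho^{-k}u(\rho\,\cdot)$.

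**Lemma 4.2.** The inequality $|Du|\le G(x,u)$ holds in each of the following cases.

1. In $\mathbb R^n\setminus\{0\}$, if $u\in\mathcal C$.
2. In $\bar B_\rho\setminus\{0\}$, if $u$ is ∞-harmonic near $\bar B_\rho$, $|u|\le|x|^k$ in $B_\rho$, $u=o(|x|^k)$ at $0$, and $|Du|\le k\rho^{k-1}$ on $\partial B_\rho$.

*Proof.* Fix $\kappa>k$. On the set where $x\ne0$, $w>0$ and $|x|^2w\ge k\kappa u^2$, consider the scale-invariant quantity
$$\mathcal R=\frac{w^{k'}}{|x|^2w-\kappa u^2}\le k'\Big(\frac w{|x|^{2k-2}}\Big)^{k'-1}.$$
We claim that $\mathcal R\le k'(k\kappa)^{k'-1}$.

This holds wherever $w\le k\kappa|x|^{2k-2}$. In particular it holds where $|x|^2w=k\kappa u^2$. In case 2 it also holds on $\partial B_\rho$ and, by (c), near $0$.

If the claim fails, $\mathcal R$ therefore attains a maximum $1/c$ at an interior point where $|x|^2w>k\kappa u^2$. In case 1, we obtain this point by maximizing over all $u\in\mathcal C$ and $|x|=1$. At that point
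$$\Psi=\kappa u^2-|x|^2w+cw^{k'}$$
has a local maximum equal to $0$, and
$$w\Psi_w=\frac{|x|^2w-k\kappa u^2}{k-1}>0,\qquad N=2\kappa uDu-2wx .$$
Lemma 4.1 gives $x\cdot Du=\kappa u$. Hence
$$|N|^2=4w(|x|^2w-\kappa^2u^2)\le4(k-1)w^2\Psi_w.$$
The second conclusion of Lemma 4.1 now gives $2(\kappa-1)w^2\le2(k-1)w^2$, which is false. This proves the claim.

Let $\kappa\downarrow k$ and scale to $|x|=1$. Where $w>k^2$, the claim becomes $u^2\le w/k-(k-1)(w/k^2)^{k'}$, that is, $\sqrt w\le g(u)$. Elsewhere $\sqrt w\le k\le g(u)$. ∎

The next lemma says that contact with $|x|^k$ propagates to the origin.

**Lemma 4.3.** Let $u$ be ∞-harmonic near $\bar B_1$, with $|u|\le|x|^k$ and $|Du|\le G(x,u)$ in $\bar B_1\setminus\{0\}$. If $u(\sigma)=1$ for a unit vector $\sigma$, then
$$u\ge U_\sigma\quad\text{in }D=\{x\in K_\sigma:|DU_\sigma|\le k\}.$$
The set $D$ lies in $\bar B_1$. It contains the segment $[0,\sigma]$ and a neighbourhood of $0$ in $K_\sigma$.

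*Proof.* The description of $D$ follows from $g\ge k=g(1)$ and the boundedness of $g$.

In any plane containing $\sigma$, use polar coordinates $(r,\vartheta)$ with $\sigma=(1,0)$. Let $U^\varepsilon=r^kF(\vartheta+\varepsilon)$. Its descending streamline from $\sigma$ is a level curve of $|DU^\varepsilon|$, namely
$$r^{k-1}g(F(\vartheta+\varepsilon))=g(F(\varepsilon)),\qquad0\le\vartheta\le2\theta-2\varepsilon .$$
This curve lies in $\bar B_1$. Put $\tilde u=F(\varepsilon)u$. Since $G$ decreases in $|u|$, differentiation in arclength along the curve gives
$$\frac{dU^\varepsilon}{ds}=-G(x,U^\varepsilon),\qquad\frac{d\tilde u}{ds}\ge-G(x,\tilde u).$$
The two functions agree at $\sigma$. Both are bounded in modulus by $F(\varepsilon)|x|^k$, and $G$ is Lipschitz in that range. Hence $\tilde u\ge U^\varepsilon$ along the curve.

Letting $\varepsilon\to0$ gives $u\ge U_\sigma$ on $\{|DU_\sigma|=k\}$. On the rest of $\partial D$ we have $U_\sigma=-|x|^k\le u$. The comparison principle finishes the proof. ∎

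**Proof of Theorem A.** Suppose first that $u=o(|x|^k)$. Let $\rho=k/(k+1)$ and $M=\sup_{B_\rho}|u|/|x|^k$.

Suppose $M>\rho^{-k}$. The supremum is attained at some $x_0\in\bar B_\rho\setminus\{0\}$. By (c),
$$|Du|\le\frac1{1-\rho}=\frac k\rho\le Mk\rho^{k-1}\quad\text{on }\partial B_\rho.$$
So Lemma 4.2 applies to $\pm u/M$. Lemma 4.3, rescaled, gives $|u|=M|x|^k$ on the segment $[0,x_0]$. This contradicts $u=o(|x|^k)$.

Thus $|u|\le(1+1/k)^k|x|^k\le\mathrm e|x|^k$ in $B_\rho$, and the same bound is trivial outside $B_\rho$. If only $u=O(|x|^k)$, apply this to smaller exponents and let them increase to $k$.

If $u-u(x_0)$ vanishes to infinite order at $x_0$, let $k\to\infty$. Then $u$ is constant in every ball about $x_0$ compactly contained in the domain. A chain of balls shows that $u$ is constant.

Finally, suppose $u$ is nonconstant and $x_0$ is a density point of $\{Du=0\}$. Let $M(r)=\sup_{B_r(x_0)}|u-u(x_0)|$. Since the order of vanishing is finite, $M(3r_j)/M(r_j)$ is bounded along some sequence $r_j\to0$. The functions $(u(x_0+r_j\cdot)-u(x_0))/M(r_j)$ subconverge in $C^1(\bar B_2)$. The limit vanishes at $0$, has zero gradient, and has supremum norm 1 on $B_1$. This is impossible. ∎

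## 5. The exponent 4/3

By (4.2), $k<4/3$ holds exactly when $2\theta>\pi/2$. We show that the directions of positive and negative contact cannot all be at obtuse angles to each other.

**Proposition 5.1.** If $1<k<4/3$, then $\mathcal C=\{0\}$.

*Proof.* Suppose not. By scaling, compactness and multiplication by a constant, some $u\in\mathcal C$ has $u(\sigma)=1$ with $|\sigma|=1$. By Lemmas 4.2 and 4.3, every limit of $\rho^{-k}u(\rho\,\cdot)$ as $\rho\to0$ lies above $U_\sigma$ on all of $K_\sigma$.

*Step 1: a maximal contact set.* For subsets $A,B$ of the unit sphere, let $\mathcal C(A,B)$ consist of those $u\in\mathcal C$ with
$$u\ge U_\sigma\ \text{ on }K_\sigma\ \ (\sigma\in A),\qquad-u\ge U_\tau\ \text{ on }K_\tau\ \ (\tau\in B).$$
These classes are compact and invariant under scaling. By compactness and Zorn's lemma, there is a maximal pair with $A\ne\emptyset$ and $\mathcal D=\mathcal C(A,B)\ne\emptyset$. Passing to limits at $0$ as above, maximality gives
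$$u\in\mathcal D,\quad|\tau|=1,\quad u(r\tau)=-r^k\text{ for some }r>0\quad\Longrightarrow\quad\tau\in B,\tag{5.1}$$
and likewise for $A$. Since $F>-1$ on $[0,2\theta)$, we also have
$$\sigma\cdot\tau\le\cos2\theta<0\qquad(\sigma\in A,\ \tau\in B).\tag{5.2}$$

Fix $\sigma\in A$. The function $f(\omega)=\min_{u\in\mathcal D}u(\omega)$ is continuous on the sphere, and positive where $\angle(\omega,\sigma)<\theta$. Let $T$ be the compact set of unit vectors $\xi\perp\sigma$ with $f(\cos\theta\,\sigma+\sin\theta\,\xi)=0$.

*Step 2: if $\xi\in T$, then $\cos2\theta\,\sigma+\sin2\theta\,\xi\in B$.* Choose $u\in\mathcal D$ vanishing at $\cos\theta\,\sigma+\sin\theta\,\xi$. In the region $0<\angle(x,\sigma)<2\theta$, we claim that $Z=\{u=U_\sigma\}$ is invariant under the flow of $DU_\sigma$.

If not, (f) gives a ball $B_\rho(c)$ touching $Z$ at a point $x_1$ with $(x_1-c)\cdot DU_\sigma(x_1)\ne0$. We may shrink the ball so that $x_1$ is the only contact point. Put $\psi=\mathrm e^{-\Lambda|x-c|^2}-\mathrm e^{-\Lambda\rho^2}$. For large $\Lambda$ and then small $\varepsilon$, the function $U_\sigma+\varepsilon\psi$ is a strict classical subsolution in a small ball about $x_1$. It lies below $u$ on the boundary of that ball and equals $u$ at $x_1$. So $u-U_\sigma-\varepsilon\psi$ has an interior minimum, which is impossible. This proves the claim.

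The descending streamline from our zero stays in the plane of $\sigma$ and $\xi$. It reaches the angle $2\theta$ at a finite positive radius, and there $u=-|x|^k$. Now apply (5.1).

*Step 3: $0\in\operatorname{conv}T$.* Otherwise there is a unit vector $e\perp\sigma$ with $e\cdot\xi<0$ for all $\xi\in T$. Let $\sigma_\varepsilon=(\sigma+\varepsilon e)/\sqrt{1+\varepsilon^2}$. We claim that, for small $\varepsilon>0$, $f$ is positive on the closed cap of radius $\theta$ about $\sigma_\varepsilon$.

Indeed, a point $\omega$ of this cap with $f(\omega)\le0$ satisfies $\omega\cdot\sigma\le\cos\theta\le\omega\cdot\sigma_\varepsilon$. Since $\cos\theta>0$, this forces $\omega\cdot e\ge0$. A limit of such points as $\varepsilon\to0$ would give some $\xi\in T$ with $e\cdot\xi\ge0$.

Hence $f\ge c>0$ on the slightly larger cap of radius $\theta(l)$ about $\sigma_\varepsilon$, for some $1<l<k$. By scale invariance, each $u\in\mathcal D$ satisfies $u\ge c|x|^k$ on the cone over this cap. In the part of the cone inside $B_1$, compare $u$ with $c$ times the Aronsson function of degree $l$, which vanishes on the lateral boundary. We obtain $u(r\sigma_\varepsilon)\ge cr^l$ for $r\le1$. This contradicts $u\le|x|^k$ as $r\to0$.

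*Step 4.* Steps 2 and 3 give $(\cos2\theta)A\subset\operatorname{conv}B$. In particular $B\ne\emptyset$. By symmetry, $(\cos2\theta)B\subset\operatorname{conv}A$. So $\operatorname{conv}A$ is mapped into itself by multiplication by $\cos^22\theta<1$, and its closure contains $0$. This contradicts (5.2). ∎

**Proof of Theorem B(2).** Let $u$ be nonconstant with $u(0)=0$, and put $M(r)=\max_{\bar B_r}|u|$. By (c), $M$ is convex, so
$$\kappa=\limsup_{r\to\infty}\frac{\log M(r)}{\log r}\in[1,4/3).$$
There are radii $r_j\to\infty$ (Pólya peaks) with
$$M(r_j)=r_j^{\kappa+o(1)},\qquad M(\rho r_j)\le(1+o(1))\rho^\kappa M(r_j)\quad\text{for each fixed }\rho>0.$$
To find them, put $\psi(s)=\log M(\mathrm e^s)-\kappa s$ and choose $s_j\to\infty$ with $\psi(s_j)=o(s_j)$. Let $\log r_j$ maximize $\psi(s)-\varepsilon_j|s-s_j|$ on $[s_j/2,2s_j]$. If $\varepsilon_j\to0$ slowly enough, then $\log r_j=s_j+o(s_j)$, and both properties follow.

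The functions $u_j=u(r_j\cdot)/M(r_j)$ subconverge in $C^1_{\rm loc}$ to some $\tilde u$ with $|\tilde u|\le|x|^\kappa$ and $\max_{\bar B_1}|\tilde u|=1$. Proposition 5.1 forces $\kappa=1$. The convex function $\max_{\bar B_r}|\tilde u|-r$ then has an interior maximum at $r=1$, so it vanishes identically. Hence $|D\tilde u(0)|=1$.

Proposition 3.4 now applies to $u_j$ on a fixed small ball, and gives
$$[Du]_{C^{0,\alpha_0}(B_{cr_j})}\le CM(r_j)r_j^{-1-\alpha_0}\to0.$$
So $u$ is affine. ∎

**Lemma 5.2.** For $1<k<4/3$ there are $C$ and $p_1$, depending on $n$ and $k$, with the following property. If $p_1\le p\le\infty$ and $u$ is $p$-harmonic in $B_1$ with $|u|\le1$, then
$$M(r):=\sup_{B_r}|u-u(0)|\le C\big(r^k+r|Du(0)|\big)\qquad(0<r\le1).$$

*Proof.* Otherwise there are counterexamples $u_j$ with $C=j$ and $p_j\ge j$. Let $r_j$ be the largest radius at which equality holds. Then $r_j\to0$. The functions $(u_j(r_j\cdot)-u_j(0))/M_j(r_j)$ have supremum norm 1 on $B_1$, and at most $\rho^k$ on $B_\rho$ for $1\le\rho\le1/r_j$. Their gradients at $0$ have length at most $1/j$.

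By Corollary 3.5 they subconverge in $C^1_{\rm loc}$. By Theorem B(2) the limit is affine, and hence zero. This is a contradiction. ∎

**Proof of Theorem B(1).** By Lemma 5.2, $u=O(|x|^k)$ for each $1<k<4/3$. Theorem A gives $|u|\le\mathrm e|x|^k$, and we let $k\uparrow4/3$. The gradient bound follows from (c) with $r=|x|$, since $2^{4/3}\mathrm e<7$. ∎

**Proof of Theorems C and D.** We separate degenerate and nondegenerate scales, as in [ATU]. Let $0<\gamma<1/3$, let $|u|\le1$ in $B_1$, and let $p$ be large in terms of $n$ and $\gamma$. Constants now depend on $n$ and $\gamma$.

For $y\in B_{1/2}$, Lemma 5.2 and (3.1) give
$$\sup_{B_r(y)}|Du|\le C\big(r^\gamma+|Du(y)|\big)\qquad(r\le1/4).\tag{5.3}$$
Put $r_y=c|Du(y)|^{1/\gamma}$, with $c$ so small that $r_y\le1/4$. If $r_y>0$, the function
$$\tilde u=\frac{u(y+r_y\cdot)-u(y)}{r_y|Du(y)|}$$
is bounded by $C$ in $B_1$ and has unit gradient at $0$. By Corollary 3.5, there is $s=s(n,\gamma)>0$ such that, for all large $p$, a rotation of $\tilde u(s\,\cdot)/s$ satisfies the hypothesis of Proposition 3.4. Hence
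$$|Du(y')-Du(y)|\le C|Du(y)|\Big(\frac{|y'-y|}{r_y}\Big)^{\alpha_0}\qquad\text{if }|y'-y|\le sr_y/8.\tag{5.4}$$
If $\gamma\le\alpha_0$, the right side is at most $C|y'-y|^\gamma$. For the remaining $y'\in B_{1/2}$, the same bound follows from (5.3) and (3.1). This proves Theorem C with $\alpha=\min(\alpha_0,1/4)$.

For finite $p$, Proposition 3.4 gives $\frac12\le|D\tilde u|\le\frac32$ in $B_{s/4}$. By (e), (5.4) then holds with exponent 1 and a constant depending also on $p$. Thus $\alpha_n(p)\ge\gamma$ for every $\gamma<1/3$ and all large $p$. The upper bound from [IM] completes the proof of Theorem D. ∎
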